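\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cq}{\check{q}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pt}{\mathrm{pt}}
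\newcommand{\vir}{\mathrm{vir}}

\begin{document}

\title[Theta functions and mirror maps]{Theta functions and mirror maps for Calabi-Yau complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for a Calabi-Yau complete intersection of any dimension, given by a nef partition on a projective toric manifold, the intrinsic mirror of Gross-Siebert is the Batyrev-Borisov mirror family reparametrized by the classical mirror map. The mirror map of these compact Calabi-Yau manifolds, including the quintic threefold, is thus produced by counting punctured curves. We also express the quantum period of any semi-Fano manifold with a simple normal crossings anti-canonical divisor as the period of a superpotential corrected by curves of Chern number zero.
\end{abstract}

\maketitle

\section{Introduction}

Mirror families are written down in two ways. In the PDE approach one starts from a family given by combinatorial data and finds its correct parametrization, the mirror map, by solving Picard-Fuchs equations \cite{COGP, Giv, LLY}. In the approach of Strominger-Yau-Zaslow one builds the family from counts of holomorphic disks, and it should then be correctly parametrized from the start. Chan-Lau-Leung-Tseng proved that the two approaches agree for compact semi-Fano toric manifolds, first under a convergence assumption \cite{CLLT1} and then unconditionally \cite{CLLT2}. Toric Calabi-Yau orbifolds were treated in \cite{CCLT}.

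In this paper we prove such an agreement for compact Calabi-Yau manifolds, where mirror maps first appeared. The role of disk counts is played by their algebraic counterpart, the punctured Gromov-Witten (GW) invariants from which Gross-Siebert \cite{GS} construct their intrinsic mirrors.

\subsection{Mirror families}
Let $Y$ be a projective toric manifold of dimension $n\ge 2$, with toric divisors $\Delta_1,\dots,\Delta_m$, homogeneous coordinates $x_1,\dots,x_m$ and primitive ray generators $v_1,\dots,v_m$. Let $I_1\sqcup\dots\sqcup I_r=\{1,\dots,m\}$ be a nef partition, meaning that each $L_a=\sum_{i\in I_a}\Delta_i$ is nef. In particular $Y$ is semi-Fano. General sections $f_a$ of $L_a$ cut out a Calabi-Yau complete intersection $Z\subset Y$.

The Batyrev-Borisov mirror $\check Z^{\mathrm{BB}}_{\cq}$ of $Z$ \cite{Bat, BB} compactifies the affine variety
\begin{equation}\label{BB}
\Big\{\check x\in(\C^\times)^m:\ \prod_i \check x_i^{\Delta_i\cdot d}=\cq^{\,d}\ \ (d\in H_2(Y)),\quad \sum_{i\in I_a}\check x_i=1\ \ (1\le a\le r)\Big\}
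\end{equation}
inside the toric variety of the polytope $\sum_a\nabla_a$, where $\nabla_a$ is the convex hull of $0$ and the $v_i$ with $i\in I_a$. Its complex parameters $\cq$ are matched with the K\"ahler parameters $q$ of $Z$ as follows. Expand the sum over effective classes
\begin{equation}\label{Ifunction}
\sum_{d}\cq^{\,d}\prod_a\prod_{c=1}^{L_a\cdot d}(L_a+cz)\prod_i\frac{\prod_{c\le 0}(\Delta_i+cz)}{\prod_{c\le \Delta_i\cdot d}(\Delta_i+cz)}=I_0+\frac{I_1}{z}+O(z^{-2}).
\end{equation}
The mirror map is $q^d=\cq^{\,d}\exp(d\cdot I_1/I_0)$, and we write $\cq(q)$ for its inverse.

The construction of Gross-Siebert starts instead from the degeneration
\begin{equation}\label{degeneration}
\prod_{i\in I_a}x_i=b_af_a\qquad(1\le a\le r)
\end{equation}
of $Z$ as $b\to 0$. Its total space has a resolution $X\to(\PP^1)^r$ on which the preimage $D$ of $\{b_1\cdots b_r=0\}$ is a simple normal crossings anti-canonical divisor. Counts of punctured curves in the fibers define a graded algebra with a basis of theta functions, and its Proj is the intrinsic mirror $\check Z^{\mathrm{GS}}_q$. This family is defined directly over the K\"ahler moduli, with no reference to periods. One therefore expects
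\begin{equation}\label{GS=BB}
\check Z^{\mathrm{GS}}_q\cong \check Z^{\mathrm{BB}}_{\cq(q)}.
\end{equation}

The problem of comparing the intrinsic mirror with the earlier constructions is raised in the introduction of \cite{GS}. Gross \cite{Gross} showed that Batyrev-Borisov duality is a case of the duality of toric degenerations, and Ruddat-Siebert \cite{RS} showed that the families reconstructed from toric degenerations are in canonical coordinates. Goncharov \cite{Gon} compared these families with the intrinsic mirrors for elliptic curves and K3 surfaces. On the symplectic side, homological mirror symmetry determines the mirror map \cite{GPS}. Bai-Haney \cite{BH} used the homological mirror theorem of \cite{GHHPS} to recover certain Batyrev mirrors from a ring of fixed point Floer cohomology groups, which conjecturally equals the ring of \cite{GS}. We know of no earlier proof of \eqref{GS=BB} in dimension three or more, even for the quintic.

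\begin{theorem}[Restatement of Theorem \ref{main}]\label{main_intro}
The isomorphism \eqref{GS=BB} holds for every nef partition on a projective toric manifold. It is induced by a linear change of the theta functions of degree one.
\end{theorem}

For the quintic threefold, the five theta functions of degree one satisfy a quintic equation whose coefficients are determined by punctured invariants. The theorem says that a linear substitution turns this equation into
$$\check x_1\check x_2\check x_3\check x_4\check x_5=\big(q-770q^2+171525q^3-\cdots\big)(\check x_1+\dots+\check x_5)^5.$$
The series in parentheses is the inverse mirror map of \cite{COGP}.

The starting point of the proof is that the total space $X$ is semi-Fano, because $-K_X$ is pulled back from $(\PP^1)^r$. So the difficulty is again caused by rational curves of Chern number zero, now on a non-toric manifold. We show that such curves, when attached to a free rational curve, contribute a product of local factors which do not depend on the free curve. It follows that traces of products of theta functions agree, up to a linear substitution, with GW invariants of a root stack of $X$. The mirror theorem for toric stacks computes these invariants. Finally, the trace turns out to be non-degenerate, so it determines the algebra.

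\begin{remark}
Our curve counts are algebraic, and we do not compare them with Lagrangian Floer theory. We require $Y$ to be smooth, and we use the K\"ahler parameters which come from the ambient toric geometry. For $r=1$, $\check Z^{\mathrm{GS}}$ is the mirror which \cite{GS} assigns to the semistable degeneration $X\to\PP^1$ near $b=0$. For $r>1$ we apply the construction of \cite{GS} to the $r$-parameter degeneration \eqref{degeneration}, rather than to a one-parameter slice of it.
\end{remark}

\subsection{Superpotentials of semi-Fano pairs}
The same local factors extend the picture of \cite{CLLT1} beyond toric manifolds. Let $X$ be any projective manifold with a nef simple normal crossings anti-canonical divisor $D=\sum_i D_i$. To each $D_i$ we attach a series $\delta_i$, which counts trees of Chern number zero attached to a curve germ transversal to $D_i$. It is the algebraic analogue of the generating function of the open GW invariants $n_{\beta_i+\alpha}$ in \cite{CLLT1}. Let $\vartheta_i$ be the theta function of $D_i$, and let $\Tr$ denote the coefficient of the unit in the theta basis.

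\begin{theorem}[Restatement of Theorem \ref{period}]\label{period_intro}
The superpotential $W=\sum_i(1+\delta_i)\vartheta_i$ satisfies
$$\frac{1}{k!}\Tr W^k=\sum_{-K_X\cdot\beta=k}\big\langle\psi^{k-2}\pt\big\rangle_{0,1,\beta}\,q^\beta\qquad(k\ge 2).$$
\end{theorem}

Identities of this kind were proved by Tonkonog \cite{Ton} for monotone Lagrangian tori, and by Mandel \cite{Man} and Tseng-You \cite{TY} under positivity assumptions on the $D_i$. Johnston \cite{Joh2} treated Fano manifolds, and You \cite{You} treated smooth $D$. The corrections $\delta_i$ vanish in all of these cases.

\subsection{Outline}
Section \ref{review} recalls the mirror algebra and the moduli spaces we need. Section \ref{null} constructs the local factors. Section \ref{traces} uses them to compute traces and to prove Theorem \ref{period_intro}. Section \ref{equivalence} contains the proof of Theorem \ref{main_intro} and some examples.

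We work over $\C$, and all stable maps have genus zero. We write $e_i$ for the standard basis vectors of $\Z^m$ and $|s|=\sum_i s_i$ for $s\in\Z^m$.

\section{Semi-Fano pairs and their mirror algebras}\label{review}

\subsection{A quick review of mirror algebras}

\begin{defn}
A semi-Fano pair $(X,D)$ consists of a connected projective manifold $X$ of dimension $n\ge2$ and a nef simple normal crossings divisor $D\in|-K_X|$. Its irreducible components $D_1,\dots,D_m$ need not be nef.
\end{defn}

Let $\Omega$ be an $n$-form on $X$ with divisor $-D$. The \emph{degree} of a curve class $\beta$ is measured by a fixed ample class. Its \emph{Chern number} is $D\cdot\beta$, and its \emph{weight} is $\bD\cdot\beta=(D_i\cdot\beta)_i\in\Z^m$. Let $\Lambda$ be the ring of formal sums $\sum c_\beta q^\beta$ over effective numerical classes, and $\fm$ its maximal ideal. When $X$ lies in a toric manifold $V$, we push classes forward to $V$ and let $\Lambda$ be the corresponding ring for $V$.

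\begin{theorem}[The mirror algebra {\cite[Theorem 1.9 and \S1.3]{GS}}]\label{GSthm}
Punctured GW invariants of $(X,D)$ define a commutative associative $\Lambda$-algebra
$$R=\bigoplus_p\Lambda\,\vartheta_p$$
with unit $\vartheta_0$, where $p$ runs over the integral points of the dual cone complex of $D$. The product preserves weights, the weight of $\vartheta_p$ being the vector of contact orders of $p$. If all intersections of the $D_i$ are connected, then $p$ runs over the vectors in $\N^m$ with $\bigcap_{p_i>0}D_i\neq\emptyset$, and $R/\fm R$ is the Stanley-Reisner ring.
\end{theorem}

Since $D$ is nef, the spans $R_{\le N}$ of the $\vartheta_p$ with $|p|\le N$ form a multiplicative filtration by free modules of finite rank. In particular the direct sum needs no completion. We write $1$ for the unit and $\vartheta_i$ for $\vartheta_{e_i}$, and $\Tr:R\to\Lambda$ takes the coefficient of $1$.

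\begin{theorem}[Weak Frobenius structure theorem {\cite[Theorem 1.3]{Joh1}}]\label{Frobenius}
For $k\ge2$,
$$\Tr(\vartheta_{i_1}\cdots\vartheta_{i_k})=\sum_\beta q^\beta\int_{[\Mbar^{\log}_\beta]^{\vir}}\psi_0^{k-2}\,\mathrm{ev}_0^*\pt.$$
Here $\Mbar^{\log}_\beta$ is the space of stable log maps of class $\beta$ whose markings $p_0,p_1,\dots,p_k$ have contact orders $0,e_{i_1},\dots,e_{i_k}$.
\end{theorem}

\subsection{Logarithmic and twisted maps}\label{maps}
Besides ordinary and log maps, we use twisted stable maps \cite{AGV, Cad} to the stack $X_\rho$ obtained by taking the $\rho$-th root along every $D_i$. Note that $c_1(X_\rho)=D/\rho$. A twisted marking has \emph{type} $s\in\Z^m$ if its age along $D_i$ is the fractional part of $s_i/\rho$. The unit class of this sector is $\one_s$, which is zero if the sector is empty. The type of a log marking is its contact order.

A marking is called \emph{ordinary} if $s=0$, \emph{simple} if $s=e_i$ for some $i$, and \emph{negative} if $|s|\le0$ and $s$ has exactly one negative entry. Negative markings will occur only for twisted maps. Degrees, types and numbers of markings will always be bounded, and $\rho$ is taken large in terms of these bounds. A simple marking then has age $1/\rho$, and a negative marking has age $1+|s|/\rho$.

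Let $f:C\to X$ be a map from a genus zero nodal curve, let $C'$ be a component not mapped into $D$, and let $y\in C'$. Denote by $T_y$ the tree attached at $y$, which is empty unless $y$ is a node. We call $\{y\}\cup T_y$ the \emph{branch} at $y$, and put
$$\mu_y=\ord_y(f|_{C'})^*D+D\cdot T_y .$$
Because $D$ is nef, $\mu_y\ge0$, and $\mu_y>0$ exactly when the image of the branch meets $D$. If $f$ underlies a log map or a twisted map, we have the balancing condition
\begin{equation}\label{balancing}
\ord_y(f|_{C'})^*D_i+D_i\cdot T_y=\sum s_i ,
\end{equation}
where the sum is over the types $s$ of the markings on the branch. For twisted maps this holds modulo $\rho$, and hence exactly.

Call an ordinary stable map \emph{transversal} if no component is mapped into $D$, and $f^*D$ is reduced and avoids the nodes and markings. Over this open locus, the space of log maps with simple markings and the space of twisted maps with simple markings are both the \'etale cover which labels the points of $f^*D$. All three virtual classes agree there. Indeed, the log and twisted obstruction theories are both given by $f^*T_X(-\log D)$, and the cokernel of $f^*T_X(-\log D)\subset f^*T_X$ accounts for moving the labelled points.

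\begin{lemma}\label{general_point}
For any bound on the degree there is a dense open set $X^\circ\subset X\setminus D$ with the following property. Every non-constant map $u:\PP^1\to X$ within the bound which meets $X^\circ$ is free, and $u^{-1}(D)$ has at least two points.
\end{lemma}

\begin{proof}
For freeness see \cite[II.3]{Kol}. Suppose that the maps with at most one point over $D$ sweep out a dense set. A subfamily then gives a generically finite map $\PP^1\times S\to X$. The pull-back of $\Omega$ yields a non-zero one-form on $\PP^1$ with at worst one simple pole, which is absurd.
\end{proof}

\section{Curves of Chern number zero}\label{null}

Fix an integer $A$. All curves in this section have degree at most $2A$. A curve or a class is called \emph{null} if its Chern number is zero. The components of a null curve are null, and a connected null curve is either contained in $D$ or disjoint from it.

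Null rational curves sweep out a closed subset of $X$, which is proper by Lemma \ref{general_point}. Let $E$ be the union of $D$ and the divisorial components of this subset. Let $\Sigma_0$ be the union of its other components and the singular locus of $E$.

\subsection{Null trees cannot be smoothed}

\begin{lemma}\label{no_smoothing}
There is a closed set $\Sigma\supset\Sigma_0$ of codimension at least two in $X$ with the following property. Let $f:C\to X$ be a limit of maps from $\PP^1$. Suppose that a node $\nu$ joins a component $C'$, which meets $E$ transversally at $\nu$, to a null tree $T$ on which $f$ is not constant. Then $f(\nu)\in\Sigma$.
\end{lemma}

\begin{proof}
We may assume that $f$ is stable and unmarked. The possible points $f(\nu)$ form a constructible subset of $E$. Suppose that it is dense in a component $E_0$, and take an irreducible family of such maps in which $f(\nu)$ dominates $E_0$. Every non-contracted component of $T$ which is joined to $\nu$ through contracted components passes through $f(\nu)$. It therefore maps into $E_0$, and sweeps out $E_0$ as $f$ varies. This stays true on a general subfamily $S$ of dimension $n-2$.

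Choose a family $B\supset S$ of dimension $n-1$ whose general member has smooth domain. We normalize $B$, pass to an \'etale neighborhood of a general point over $S$, and resolve the singularities of the total space by chains of rational curves. This gives a family of nodal curves $\cC\to B$ and a map $\Phi:\cC\to X$, with $\cC$, $B$ and the divisor $S$ all smooth. Every contracted component of $T$ has at least two nodes.

Regard a component $T_v$ of $T$ as a divisor in $\cC$. Let $h_v$ be its multiplicity in $\Phi^*E$, and $\ell_v$ its distance from $C'$ in the dual graph. The multiplicity of $C'$ is zero, and by transversality that of the adjacent component of $T$ is at most one. If $T_v$ is contracted, then $\Phi^*E$ has degree zero on its fibers, so
$$\sum_{w\text{ adjacent to }v}(h_w-h_v)\le0 .$$
Thus if $h$ increases by at most one on entering a contracted component, we can leave it, moving away from $C'$, so that $h$ again increases by at most one. In this way we reach a non-contracted component $T_v$ with $h_v\le\ell_v$. This divisor dominates $E_0$. Hence $\Phi$ is generically finite, and its Jacobian vanishes along $T_v$ to order exactly $h_v-1$.

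On the other hand, let $\cC\to\overline{\cC}$ contract $T$ fiberwise. This map is a sequence of blow-ups of smooth points of the fibers over $S$, and $T_v$ has discrepancy $\ell_v$. Since $T$ is null, $\Phi^*K_X$ is the pull-back of a line bundle $\mathcal K$ on $\overline{\cC}$. The Jacobian is a section of $K_{\cC}\otimes\Phi^*K_X^{-1}$, so it is the pull-back of a regular section of $K_{\overline{\cC}}\otimes\mathcal K^{-1}$. It therefore vanishes along $T_v$ to order at least $\ell_v$. This contradicts $h_v-1<\ell_v$.
\end{proof}

\subsection{Local factors}
We treat the two targets $X$ and $X_\rho$ together.

\begin{defn}
A stable map $u$ to $X$ with ordinary markings is good if it is non-constant and free on every component, avoids $\Sigma$, and meets $E$ transversally away from the nodes and markings.
\end{defn}

Good maps form a smooth open substack of the expected dimension, and the evaluation map from its universal curve to $X$ is smooth. In particular, the general member of each component of the space of free maps from $\PP^1$ is good.

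\begin{defn}
A decoration $\ba$ of a good map $u$ assigns to each $y\in u^{-1}(E)$ a datum $\ba_y$, consisting of an effective null class $\alpha_y$, possibly zero. If the target is $X_\rho$ and $u(y)\in D_l$, the datum also includes a labelled set of markings. One of these is simple, the others are negative with $|s|=0$, and the sum of their types is $e_l+\bD\cdot\alpha_y$. We call $\ba_y$ trivial if $\alpha_y=0$ and there are no negative markings.
\end{defn}

Fix a moduli space $\Mbar$ of stable maps to $X$ or $X_\rho$. Let $\cG$ be the stack of decorated good maps with the same total class and markings. It is \'etale over the stack of good maps. Let $\cU\subset\Mbar$ be the set of maps obtained from a good map, the \emph{core}, by placing at each $y\in u^{-1}(E)$ a branch with the class and markings prescribed by a decoration. The core is unique, being the union of the components of positive Chern number.

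If the core has Chern number $k$ and $l$ ordinary markings, then $\cG$ has dimension $n-3+k+l$. This is also the virtual dimension of $\cU$. For $X_\rho$ the reason is that $c_1$ contributes $k/\rho$, the $k$ simple markings contribute $1-1/\rho$ each, and the negative markings contribute nothing.

\begin{prop}\label{open}
The set $\cU$ is open in $\Mbar$, and taking the core defines a proper morphism $c:\cU_{\mathrm{red}}\to\cG$.
\end{prop}

\begin{proof}
Consider a one-parameter family with special fiber in $\cU$, and a node $\nu$ joining the core to a tree $T$. We claim that $\nu$ is not smoothed. Suppose it is. After a base change, take the irreducible component through $\nu$ of the total space of the coarse curve. Its general fiber is smooth, and its special fiber contains a subtree $T'\subset T$ attached to the core at $\nu$.

If $T'$ is not contracted, Lemma \ref{no_smoothing} gives $f(\nu)\in\Sigma$, whereas the core avoids $\Sigma$. If $T'$ is contracted, then by stability it carries at least two points which are twisted markings or unsmoothed nodes. A twisted marking maps to $D$. Beyond an unsmoothed node lies a null tree, which is non-constant or carries twisted markings, and so maps into $E\cup\Sigma_0$. Hence at least two points of the general fiber specialize to $T'$ and map to $E$. But the core is transversal to $E$ and $T'$ is contracted, so there is only one such point. This proves the claim.

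The general fiber therefore splits in the same way as the special fiber. Its core is good, since goodness is an open condition, and its branches lie over points of $E$. As $\cU$ is constructible, it is open. The claim also shows that the universal curve over $\cU_{\mathrm{red}}$ splits at these nodes, which defines $c$.

Finally, suppose that the cores of a family in $\cU$ have a limit in $\cG$. The limit of the family in $\Mbar$ is then obtained by attaching the stable limits of the branches to the limiting core. It lies in $\cU$, so $c$ is proper.
\end{proof}

We can now write $c_*[\cU]^{\vir}=n\,[\cG]$ for a locally constant rational function $n(u,\ba)$ on $\cG$. Ordinary markings do not affect it, because virtual classes pull back under forgetful maps. It equals one if all the $\ba_y$ are trivial.

\begin{prop}\label{factorization}
There are rational numbers $n_{E_0}(\ba_y)$, depending only on a component $E_0$ of $E$ and a local datum, such that
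$$n(u,\ba)=\prod_{y\in u^{-1}(E)}n_{E(y)}(\ba_y)$$
for all decorated good maps of total degree at most $A$. Here $E(y)$ is the component containing $u(y)$. Trivial data have factor one. For $E_0\not\subset D$ the factors are the same for $X$ and $X_\rho$.
\end{prop}

\begin{proof}
First let $u\cup u'$ be obtained by gluing two decorated good maps at a point outside $E$. Then
\begin{equation}\label{splitting}
n(u\cup u',\ba\cup\ba')=n(u,\ba)\,n(u',\ba').
\end{equation}
To see this, restrict $c_*[\cU]^{\vir}=n[\cG]$ to the smooth divisor of $\cG$ on which the new node persists. Its pull-back by $c$ is the corresponding boundary divisor of $\cU_{\mathrm{red}}$. The splitting axiom \cite{Beh, AGV} identifies the restriction of $[\cU]^{\vir}$ with the Gysin pull-back, by the diagonal of $X$, of the product of the two virtual classes. This pull-back commutes with proper push-forward, and the evaluation maps of good maps are smooth. So \eqref{splitting} follows.

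Next let $y$ on $u$ and $y'$ on $u'$ be points over the same component $E_0$. We claim that $n(u,\ba)\,n(u',\ba')$ is unchanged when $\ba_y$ and $\ba'_{y'}$ are exchanged. Evaluation at $y$ is a smooth map from the stack of decorated good maps to $E_0$, and likewise for $y'$. So after a deformation we may assume that $u(y)=u'(y')$. Glue $y$ to $y'$, and let $w$ be the resulting map. It is not good, but $w^*T_X$ is globally generated. Hence $w$ has a smooth local deformation space $B$, and the map from the universal curve to $X$ is smooth at the node.

The preimage of $E_0$ near the node is therefore a connected manifold $\widetilde B$, finite of degree two over $B$. The remaining points of $w^{-1}(E)$ extend to sections over $B$. The good maps form the complement of a proper analytic subset of $B$, over which $\widetilde B$ is a connected unramified double cover. So some loop of good maps exchanges the two points of $\widetilde B$ and fixes all other points over $E$. We can base this loop at a good map $u_1\cup u_1'$, obtained by gluing small deformations of $u$ and $u'$ at a nearby point outside $E$. Since $n$ is locally constant, the claim follows from \eqref{splitting}.

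Now apply the claim with $u'=u$ and $\ba'$ trivial. This moves one datum at a time to a separate copy of $u$, and shows that $n(u,\ba)$ is a product of multiplicities of decorations with a single non-trivial datum. Applying the claim with $u'$ arbitrary and $\ba'$ trivial shows that such a multiplicity depends only on $E_0$ and the datum. If $E_0\not\subset D$, it is computed on the locus of transversal maps, where the theories of $X$ and $X_\rho$ agree.
\end{proof}

The factors can be computed at a general free curve, so they do not change when $A$ is increased.

\begin{defn}\label{delta}
For a prime divisor $E_0\subset X$, put
$$\delta_{E_0}=\sum_{\alpha\neq0}n_{E_0}(\alpha)\,q^\alpha ,$$
where the factors are those of the target $X$. We set $\delta_{E_0}=0$ if $E_0$ is not swept out by null rational curves or meets no free rational curve. We write $\delta_i$ for $\delta_{D_i}$.
\end{defn}

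\section{Traces of theta functions}\label{traces}

We prove the identities of this section modulo terms of degree greater than $A$, for each $A$. The reduction to free curves with fixed domain follows Keel-Yu \cite{KY} and Mandel \cite{Man}. The new point is the treatment of the null curves.

\subsection{Curves through a general point}
Let $k\ge2$, and let $(o,\zeta_1,\dots,\zeta_k)\in X\times\C^k$ be general.

\begin{lemma}\label{general_fiber}
Let $f:C\to X$ have degree at most $A$, and let $C_0=\PP^1$ be a component with $f(\infty)=o$. Suppose that $\mu_y=1$ for $y=\zeta_1,\dots,\zeta_k$, and that $\mu_y=0$ at all other points of $C_0$. Then $u=f|_{C_0}$ is good, $u^*D=\sum_j\zeta_j$, and all the trees $T_y$ are null. There are finitely many such $u$.
\end{lemma}

\begin{proof}
If $u$ were constant, $T_{\zeta_1}$ would be a curve of Chern number one through $o$, contrary to Lemma \ref{general_point}. So $u$ is free, and $u^*D$ is the sum of $k'$ of the $\zeta_j$ for some $k'\le k$. Such maps move in a family of dimension $n+k'$. If $\zeta_j$ is one of the remaining points, then $u(\zeta_j)$ lies on a rational curve of Chern number at most one, and so is not in $X^\circ$. For given $u$ this leaves finitely many possibilities for $\zeta_j$.

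Since $(o,\zeta)$ is general in a space of dimension $n+k$, we get $k'=k$. The same dimension count shows that there are finitely many $u$, and that each is a general member of its family.
\end{proof}

For $\mathbf i=(i_1,\dots,i_k)$, let $N_\beta(\mathbf i)$ be the number of maps $u:\PP^1\to X$ of class $\beta$ such that $u(\infty)=o$ and $u^*D_i=\sum_{j:\,i_j=i}\zeta_j$ for all $i$. Put
\begin{equation}\label{naive}
\langle\mathbf i\rangle=\sum_\beta N_\beta(\mathbf i)\,q^\beta\prod_{E_0\not\subset D}(1+\delta_{E_0})^{E_0\cdot\beta}.
\end{equation}

Now consider log maps or twisted maps with an ordinary marking $p_0$, simple markings $p_1,\dots,p_k$, and possibly some negative markings.

\begin{lemma}\label{psi}
The integral of $\psi_0^{k-2}\mathrm{ev}_0^*\pt$ is the virtual degree of the map to $X\times\overline M_{0,k+1}$ given by $f(p_0)$ and the modulus of $(p_0,\dots,p_k)$. Every map in the general fiber satisfies the hypotheses of Lemma \ref{general_fiber}. Its negative markings have $|s|=0$ and lie on the branches at the $\zeta_j$.
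\end{lemma}

\begin{proof}
Let $f(p_0)=o$. Suppose that the component $C'$ carrying $p_0$ is contracted by the map to $\overline M_{0,k+1}$. Then all simple markings lie on one branch of $C'$. If $f|_{C'}$ is non-constant, put $C''=C'$. Otherwise stability provides another branch of $C'$, and in it a non-contracted component $C''$ through $o$. In both cases all simple markings lie on one branch of $C''$. By Lemma \ref{general_point}, some other branch of $C''$ meets $D$. It has $\mu_y>0$, whereas \eqref{balancing} gives $\mu_y\le0$. This is a contradiction.

Hence $\psi_0$ is pulled back from $\overline M_{0,k+1}$, where $\psi_0^{k-2}$ is the class of a point. This proves the first statement.

In the general fiber, $p_0$ is the point $\infty$ of a component $C_0=\PP^1$, and $p_j$ lies on the branch at $\zeta_j$. By \eqref{balancing}, $\mu_{\zeta_j}\le1$, and $\mu_y\le0$ at the other points. A branch with a non-ordinary marking meets $D$, so it has $\mu_y\ge1$. The remaining statements follow.
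\end{proof}

\subsection{Logarithmic maps}

\begin{prop}\label{log}
For $k\ge2$ we have $\Tr(\vartheta_{i_1}\cdots\vartheta_{i_k})=\langle\mathbf i\rangle$.
\end{prop}

\begin{proof}
By Theorem \ref{Frobenius} and Lemma \ref{psi}, the trace is a virtual count of log maps which consist of a good core and null trees. We show that no tree is attached at any $\zeta_j$. The maps are then transversal, and Proposition \ref{factorization} gives \eqref{naive}.

Suppose that for general $(o,\zeta)$ some map has a tree $T$ at $\zeta_j$. This tree is null and meets $D$, so it maps into $D$. It carries only the marking $p_j$, so by stability it has a non-contracted component $T_1$ through $f(\zeta_j)$. The cores of these maps are dense in a component of the space of free maps. Hence $f(\zeta_j)$ is a general point of some $D_l$. We can therefore find a family $f:\cC\to X$ of such log maps, over a smooth variety $S$ of dimension $n-2$, in which $T_1$ sweeps out $D_l$.

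After shrinking $S$ and changing the log structure by pull-back, we may assume that the base is the product of $S$ and the standard log point, with generator $t$. The log differentials of this base are generated by $\Omega^1_S$ and $d\log t$, so they have rank $n-1$. Trivializing their determinant, we may view $f^*\Omega$ as a section $\eta$ of $\omega_{\cC/S}(p_0+\dots+p_k)$.

Along the core, $f^*\Omega$ is an ordinary $n$-form on a variety of dimension $n-1$, so $\eta$ vanishes there. Thus $\eta|_T$ has no pole at the node $\zeta_j$. It is a section of $\omega_T(p_j)$, and so it vanishes too.

On the other hand, near a general point of $D_l=\{x=0\}$ we can write $\Omega=d\log x\wedge\Omega'$, where $\Omega'$ restricts to a volume form on $D_l$. At the generic point of the family of curves $T_1$, the log pull-back of $x$ is $t^h$ times a unit, with $h>0$. Hence $f^*\Omega=h\,d\log t\wedge f^*\Omega'$ there. This is non-zero because $T_1$ sweeps out $D_l$, and we have a contradiction.
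\end{proof}

\subsection{Twisted maps}
Let $\tau=\sum_s\tau_s\one_s$ be a finite sum over negative types, where $\tau_s\in\fm$ has weight $-s$. For classes $\gamma_1,\dots,\gamma_k$ on $X_\rho$ put
$$\langle\!\langle\gamma_1,\dots,\gamma_k\rangle\!\rangle=\sum_{\beta,\,t}\frac{q^\beta}{t!}\big\langle\psi^{k-2}\pt,\gamma_1,\dots,\gamma_k,\tau,\dots,\tau\big\rangle^{X_\rho}_{0,1+k+t,\beta}.$$

\begin{prop}\label{twisted}
For large $\rho$ there are elements $\theta_i\in\bigoplus_l\Lambda\vartheta_l$ of weight $e_i$, with $\theta_i\equiv\vartheta_i$ modulo $\fm$, such that for $2\le k\le A$
$$\langle\!\langle\one_{e_{i_1}},\dots,\one_{e_{i_k}}\rangle\!\rangle=\Tr(\theta_{i_1}\cdots\theta_{i_k})$$
modulo terms of degree greater than $A$.
\end{prop}

\begin{proof}
Using the local factors of $X_\rho$, define
$$M_{il}=\sum_{\alpha,\,t}\ \sum_{s^1,\dots,s^t}\frac{q^\alpha\,\tau_{s^1}\cdots\tau_{s^t}}{t!}\;n_{D_l}(\alpha;e_i,s^1,\dots,s^t),\qquad\theta_i=\sum_lM_{il}\vartheta_l .$$
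Factors of non-trivial data which do not occur in total degree at most $A$ are set to zero. Every datum satisfies $e_i+\sum_js^j=e_l+\bD\cdot\alpha$, so $M_{il}$ has weight $e_i-e_l$. Modulo $\fm$ only the trivial datum remains, so $M$ is congruent to the identity matrix.

By Lemmas \ref{psi} and \ref{general_fiber}, the general fiber lies in $\cU$. Its virtual degree is the sum of $n(u,\ba)$ over the decorated good maps in it. If the core meets $D_{l_j}$ at $\zeta_j$, summing over the data at $\zeta_j$ gives the factor $M_{i_jl_j}$. The points over $E\setminus D$ give the product in \eqref{naive}. So the left hand side equals
$$\sum_{l_1,\dots,l_k}M_{i_1l_1}\cdots M_{i_kl_k}\,\langle l_1,\dots,l_k\rangle ,$$
and Proposition \ref{log} finishes the proof.
\end{proof}

\subsection{The superpotential}
The next proof uses the map from a space of based maps to a symmetric product, an idea which goes back to Givental \cite{Giv} and Braverman \cite{Bra}.

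\begin{theorem}\label{period}
Let $(X,D)$ be a semi-Fano pair and $W=\sum_i(1+\delta_i)\vartheta_i$. For $k\ge2$,
$$\frac1{k!}\Tr W^k=\sum_{D\cdot\beta=k}\big\langle\psi^{k-2}\pt\big\rangle_{0,1,\beta}\,q^\beta .$$
\end{theorem}

\begin{proof}
Fix $\beta$ with $D\cdot\beta=k$. Let $\cZ$ be the space of stable maps to $X\times\PP^1$ of class $(\beta,1)$ which have no node over $\infty$ and send the point over $\infty$ to $o$. It has virtual dimension $k$. The group $\C^\times$ acts through $\PP^1$, with tangent weight $z$ at $0$. A fixed map is constant on the parametrized component and has a single tree at $0$. So virtual localization \cite{GP} gives
\begin{equation}\label{localization}
\int_{[\cZ]^{\vir}}1=\Big\langle\frac{\pt}{z(z-\psi)}\Big\rangle_{0,1,\beta}=z^{-k}\big\langle\psi^{k-2}\pt\big\rangle_{0,1,\beta}.
\end{equation}

Define $\pi:\cZ\to\mathrm{Sym}^k\C$ by $f\mapsto\sum_y\mu_y[y]$, where $y$ runs over the parametrized component. The sum of the $\mu_y$ over a disk whose boundary avoids this divisor is a relative Chern number of $f^*\mathcal O(D)$, and so is locally constant in $f$. As all $\mu_y\ge0$, the map $\pi$ is continuous.

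We claim that $\pi$ is proper. Take a sequence in $\cZ$ with bounded image under $\pi$. Its members send everything over a fixed neighborhood of $\infty$ into $X\setminus D$. Mark the point over $\infty$, and suppose that a limit has a tree over $\infty$. By stability this tree has a non-contracted component through $o$. By Lemma \ref{general_point}, this component has a branch with $\mu_y>0$ which does not lead to the parametrized component. Nearby maps must then meet $D$ over points close to $\infty$, a contradiction.

Hence $\pi_*[\cZ]^{\vir}=N\,[\mathrm{Sym}^k\C]$ in equivariant Borel-Moore homology, for some number $N$. The weights on $\mathrm{Sym}^k\C$ are $z,2z,\dots,kz$, so \eqref{localization} equals $N/(k!\,z^k)$.

We compute $N$ over a general divisor $\sum_j\zeta_j$. By Lemma \ref{general_fiber}, the fiber consists of maps in $\cU$ together with a parametrization of the core. Near this fiber the virtual class is pulled back from $\cU$, up to imposing the condition at $\infty$. Proposition \ref{factorization} now gives a factor $1+\delta_{E_0}$ for every point of the core over a component $E_0$ of $E$. So $N$ is the coefficient of $q^\beta$ in
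$$\sum_{\mathbf i}(1+\delta_{i_1})\cdots(1+\delta_{i_k})\,\langle\mathbf i\rangle .$$
This sum is $\Tr W^k$ by Proposition \ref{log}.
\end{proof}

\section{Equivalence between the mirror map and the theta function approach}\label{equivalence}

\subsection{Traces for toric complete intersections}\label{ci}
Let $V$ be a projective toric manifold. Divide its toric divisors into \emph{boundary divisors} $D_1,\dots,D_m$ and other divisors $B_\nu$. Suppose that $\sum_iD_i$ is nef, and that the $B_\nu$ are partitioned into groups whose sums $\cL_1,\dots,\cL_r$ are nef. Let $X\subset V$ be cut out by sections of the $\cL_a$, transversally to all torus orbits. Assume that $X$ is connected of dimension at least two, and that each $D_i\cap X$ is irreducible or empty. Then $X$ and $\sum_iD_i\cap X$ form a semi-Fano pair. We put $\vartheta_i=0$ when $D_i\cap X$ is empty.

For an effective class $\beta$ of $V$, let
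$$\Gamma_\beta=\prod_a\prod_{c=1}^{\cL_a\cdot\beta}(\cL_a+cz)\prod_\nu\frac{\prod_{c\le0}(B_\nu+cz)}{\prod_{c\le B_\nu\cdot\beta}(B_\nu+cz)} .$$
This is homogeneous of degree zero in $z$ and the divisor classes. So $\Gamma_\beta=c_\beta+O(z^{-1})$, where
$$c_\beta=\frac{\prod_a(\cL_a\cdot\beta)!}{\prod_\nu(B_\nu\cdot\beta)!}$$
if all $B_\nu\cdot\beta\ge0$, and $c_\beta=0$ otherwise. For $\bk\in\Z^m$ define $\Pi_\bk$, and define $\Pi'\in H^2(V)\otimes\fm$, by
$$\Pi_\bk=\sum_{\bD\cdot\beta=\bk}c_\beta\,\cq^{\,\beta},\qquad\sum_{\bD\cdot\beta=0}\Gamma_\beta\,\cq^{\,\beta}=\Pi_0+\frac{\Pi'}z+O(z^{-2}).$$
From now on $q$ and $\cq$ are related by
\begin{equation}\label{mirror_map}
q^\beta=\cq^{\,\beta}\exp(\beta\cdot\Pi'/\Pi_0).
\end{equation}
This is an automorphism of $\Lambda$ which preserves weights.

The root stack $V_\rho$ along the $D_i$ is a toric stack, and $X_\rho\subset V_\rho$ is cut out by sections of convex line bundles. As in Tseng-You \cite{TY}, we extend the $I$-function by the simple sectors:
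$$I=z\,e^{\log\cq/z}\sum_{\beta}\sum_{\bk\in\N^m}\cq^{\,\beta}\frac{\xi^\bk}{\bk!\,z^{|\bk|}}\,\Gamma_\beta\prod_i\frac{\prod_{c\le0}(D_i/\rho+cz)}{\prod_{c\le-s_i/\rho}(D_i/\rho+cz)}\,\one_s .$$
Here $s=\bk-\bD\cdot\beta$, the index $c$ in the $i$-th factor runs over $-s_i/\rho+\Z$, and $\log\cq$ is the class in $H^2(V)$ whose pairing with $\beta$ is $\log\cq^{\,\beta}$.

\begin{theorem}[Mirror theorem for toric stacks {\cite[Theorem 25]{CCIT}}]\label{CCITthm}
Suppose that $I=Fz+G+O(z^{-1})$ with $F$ scalar-valued. Then, after restriction to $X_\rho$, the series $I/F$ is the $J$-function of $X_\rho$ at the point $G/F$.
\end{theorem}

The hypothesis holds here. Indeed, $I$ is homogeneous of degree one for the Chen-Ruan grading if $z$, $\xi_i$ and $\cq^{\,\beta}$ are given the non-negative degrees $1$, $1-1/\rho$ and $\sum_iD_i\cdot\beta/\rho$.

\begin{theorem}\label{trace_formula}
There are elements $y_i\in R_{\le1}$ of weight $e_i$, with $y_i\equiv\vartheta_i$ modulo $\fm$, such that
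\begin{equation}\label{moments}
\Tr\big(y_1^{k_1}\cdots y_m^{k_m}\big)=\Pi_\bk/\Pi_0\qquad\text{for all }\bk\in\N^m .
\end{equation}
\end{theorem}

\begin{proof}
We first work modulo the terms of degree greater than $A$ and those with $|\bk|>A$, and take $\rho$ large. The $i$-th factor in $I$ is then $1$ if $s_i\ge0$, and $\rho/(D_i-s_iz)$ if $s_i<0$. So the highest power of $z$ in the term indexed by $(\beta,\bk)$ is at most
$$1-|\bk|-\#\{i:s_i<0\}.$$
Moreover $|s|\le|\bk|$, because $\sum_iD_i$ is nef. Only three kinds of terms can therefore contribute to $F$ and $G$:
\begin{enumerate}
\item $\bk=0$ and $s\ge0$, which forces $s=0$;
\item $\bk=0$ and $s$ is a negative type;
\item $\bk=e_i$ and $s\ge0$, so that $s=0$ or $s=e_l$ for some $l$.
\end{enumerate}
We obtain $F=\Pi_0$ and
$$\frac GF=\log q+\tau+\sum_i\xi_i\frac{\Pi_{e_i}}{\Pi_0}+\eta,\qquad\eta=\sum_{i,l}\xi_i\frac{\Pi_{e_i-e_l}}{\Pi_0}\one_{e_l}.$$
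Here $q$ is given by \eqref{mirror_map}. The term $\tau$ is a sum over negative types $s$ of constant multiples of $(\Pi_{-s}/\Pi_0)\one_s$, so Proposition \ref{twisted} applies to it.

Now compare the coefficients of the untwisted unit class in $I/(zF)$ and $J/z$. In $I$ this coefficient comes from the terms with $s=0$. In $J$ it comes from the invariants with a descendant of the point class. With $k$ simple markings and any number of negative ones, the virtual dimension is $n+k-2$, so only $\psi^{k-2}\pt$ contributes. The string and divisor equations then give
$$\sum_{\bk}\frac{\xi^\bk}{\bk!\,z^{|\bk|}}\frac{\Pi_\bk}{\Pi_0}=\exp\Big(\sum_i\frac{\xi_i\Pi_{e_i}}{z\,\Pi_0}\Big)\Big(1+\sum_{k\ge2}\frac{\langle\!\langle\eta,\dots,\eta\rangle\!\rangle}{k!\,z^k}\Big),$$
where the $k$-th term has $k$ insertions of $\eta$. By Proposition \ref{twisted}, and since $\Tr\theta_l=0$, the right hand side is $\Tr\exp(\sum_i\xi_iy_i/z)$ for
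$$y_i=\frac1{\Pi_0}\Big(\Pi_{e_i}+\sum_l\Pi_{e_i-e_l}\,\theta_l\Big).$$
These elements have the required weights and reductions, and they satisfy \eqref{moments} up to the chosen order.

It remains to remove the truncation, since the $\theta_l$ may depend on it. The conditions \eqref{moments} are countably many polynomial equations in the countably many coefficients of the $y_i$. We have solved every finite subsystem, so the equations lie in a common maximal ideal. Its residue field has at most countable dimension over $\C$, and hence equals $\C$. This gives a solution of the whole system.
\end{proof}

\subsection{The degeneration}\label{deg}
We return to the nef partition on $Y$ from the introduction. On $Y\times(\PP^1)^r$ consider the toric divisors
$$\widetilde\Delta_i=\Delta_i\times(\PP^1)^r,\qquad G_a=\{b_a=0\},\qquad F_a=\{b_a=\infty\}.$$
For $i=1,\dots,m$ in turn, blow up $\widetilde\Delta_i\cap G_a$, where $i\in I_a$. Call the exceptional divisor $D_i$, and keep the same names for strict transforms. The result is a projective toric manifold $V$. On it, $\Delta_i$ pulls back to $D_i+\widetilde\Delta_i$, and $\{b_a=0\}$ pulls back to $G_a+\sum_{i\in I_a}D_i$.

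Take the $D_i$ and the $G_a$ as the boundary divisors of $V$. Their sum is pulled back from an ample divisor on $(\PP^1)^r$, so it is nef. Put
$$\cL_a=F_a+\sum_{i\in I_a}\widetilde\Delta_i\ \sim\ G_a+L_a .$$
The divisor on the left is disjoint from $G_a$, and $L_a$ is base point free. So this divisor, together with the divisors $G_a+\{f=0\}$ for $f\in H^0(Y,L_a)$, spans a base point free linear system. Let $X$ be the intersection of general members of these $r$ systems. If $g_a$, $\varphi_a$, $\tilde x_i$ are the homogeneous coordinates of $G_a$, $F_a$, $\widetilde\Delta_i$, then $X$ is given by
\begin{equation}\label{Xeq}
g_af_a=\varphi_a\prod_{i\in I_a}\tilde x_i\qquad(1\le a\le r).
\end{equation}
By Bertini's theorem $X$ is transversal to all torus orbits. It is disjoint from the $G_a$. On the open torus \eqref{Xeq} is the same as \eqref{degeneration}, so $X$ is a resolution of that family. Near $b=0$ it is semistable.

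\begin{lemma}\label{strata}
For $J\subset\{1,\dots,m\}$, the stratum $X\cap\bigcap_{i\in J}D_i$ is irreducible if the $v_i$ with $i\in J$ span a cone of the fan of $Y$, and is empty otherwise.
\end{lemma}

\begin{proof}
By transversality, every component of the stratum meets the open orbit of $\bigcap_{i\in J}D_i$. On this orbit \eqref{Xeq} forces all $f_a\neq0$. Over the open set $\{f_1\cdots f_r\neq0\}\subset Y$, the family \eqref{degeneration} is the graph of a morphism, and the centers of the blow-ups cut out the Cartier divisors $\Delta_i$ on it. So there the projection $X\to Y$ is an isomorphism taking $D_i$ to $\Delta_i$. The open set meets every toric stratum of $Y$, and the lemma follows.
\end{proof}

Thus Section \ref{ci} applies to $X\subset V$. The theta functions are indexed by the set $\mathcal P$ of vectors $p\in\N^m$ supported on a cone of the fan. The map $p\mapsto\sum_ip_iv_i$ is a bijection from $\mathcal P$ to the lattice of the fan.

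We use the following classes in $H_2(V)$. For $d\in H_2(Y)$, let $\hat d$ be the class $d$ in $\bigcap_aG_a\cong Y$. Let $\epsilon_j$ be the class of a general fiber of the $j$-th blow-up, and $\phi_{a'}$ that of a general line in the direction of the $a'$-th factor $\PP^1$. These classes generate $H_2(V)$, and their intersection numbers are as follows.
$$\begin{array}{c|cccc}
 & D_i & \widetilde\Delta_i & G_a & F_a\\ \hline
\hat d & \Delta_i\cdot d & 0 & -L_a\cdot d & 0\\
\epsilon_j & -[i=j] & [i=j] & [j\in I_a] & 0\\
\phi_{a'} & 0 & 0 & [a=a'] & [a=a']
\end{array}$$
A bracket denotes $1$ if the enclosed statement holds and $0$ otherwise.

The classes of weight zero are those of the form $\hat d+\sum_i(\Delta_i\cdot d)\epsilon_i$. This is the class $d$ in a general fiber $Y$ of $V\to(\PP^1)^r$, and we denote it simply by $d$. On that fiber, the series $\sum_{\bD\cdot\beta=0}\Gamma_\beta\cq^{\,\beta}$ restricts to \eqref{Ifunction}. So for these classes \eqref{mirror_map} is the classical mirror map of $Z$.

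Let $\Lambda_0$ be the quotient of $\Lambda$ by the classes not contracted by $V\to(\PP^1)^r$, and $K$ its field of fractions. The algebra $R_0=R\otimes_\Lambda\Lambda_0$ is defined by the punctured curves in the fibers of the degeneration. It is $\N^r$-graded, with $\vartheta_p$ in degree $(\sum_{i\in I_a}p_i)_a$. The intrinsic mirror $\check Z^{\mathrm{GS}}_q$ is the Proj of the part of $R_0\otimes K$ in degrees $(N,\dots,N)$, $N\ge0$.

\subsection{The main theorem}
Recall that a primitive collection is a minimal set of rays which does not span a cone. If $\mathbf j\in\{0,1\}^m$ is its indicator vector, there is a unique $\mathbf c\in\mathcal P$ with $\sum_ij_iv_i=\sum_ic_iv_i$. The class $d\in H_2(Y)$ with $(\Delta_i\cdot d)_i=\mathbf j-\mathbf c$ is effective and non-zero \cite{Bat91}. In the polynomial ring $\Lambda[y]=\Lambda[y_1,\dots,y_m]$ we put
\begin{equation}\label{relations}
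w_a=\cq^{\,\phi_a}+\sum_{i\in I_a}\cq^{\,\epsilon_i}y_i,\qquad Q_{\mathbf j}=y^{\mathbf j}-\cq^{\,\hat d}\,y^{\mathbf c}\prod_aw_a^{L_a\cdot d}.
\end{equation}

\begin{theorem}\label{main}
Let $Y$ be a projective toric manifold with a nef partition, and let $R$ be the mirror algebra of the degeneration $(X,D)$. There are $\Lambda$-linear combinations $y_i$ of $1,\vartheta_1,\dots,\vartheta_m$, with $y_i\equiv\vartheta_i$ modulo $\fm$, for which
$$R=\Lambda[y_1,\dots,y_m]\big/\big(Q_{\mathbf j}:\ \mathbf j\text{ a primitive collection}\big),$$
where $\cq=\cq(q)$ is the inverse of \eqref{mirror_map}. Moreover $\check Z^{\mathrm{GS}}_q\cong\check Z^{\mathrm{BB}}_{\cq(q)}$ over $K$.
\end{theorem}

Take the elements $y_i$ which Theorem \ref{trace_formula} attaches to the divisors $D_i$. They define a homomorphism $\Theta:\Lambda[y]\to R$. Let $\Pi:\Lambda[y]\to\Lambda$ be the linear map $\Pi_0\cdot\Tr\circ\,\Theta$, so that $\Pi(y^\bk)=\Pi_\bk$, with weight zero along the $G_a$.

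By the table, the classes which occur in $\Pi_\bk$ are
\begin{equation}\label{classes}
\beta=\hat d+\sum_it_i\epsilon_i+\sum_a\Big(\sum_{i\in I_a}k_i\Big)\phi_a,\qquad t_i=\Delta_i\cdot d-k_i\ge0 .
\end{equation}
For these classes $\cL_a\cdot\beta=L_a\cdot d$, and $c_\beta$ is a product of multinomial coefficients. Writing $[y^{\bk}]$ for the coefficient of a monomial, we get for all $\Phi\in\Lambda[y]$
\begin{equation}\label{Pi}
\Pi(\Phi)=\sum_{d:\ \Delta_i\cdot d\ge0\ \forall i}\cq^{\,\hat d}\ \Big[\prod_iy_i^{\Delta_i\cdot d}\Big]\Big(\Phi\prod_aw_a^{L_a\cdot d}\Big).
\end{equation}

\begin{lemma}\label{radical}
We have $\Pi(Q_{\mathbf j}\Phi)=0$ for all $\Phi\in\Lambda[y]$.
\end{lemma}

\begin{proof}
Let $d_0$ be the class of the primitive collection. In \eqref{Pi}, the term of $\Pi(y^{\mathbf j}\Phi)$ indexed by $d$ equals the term of $\Pi\big(\cq^{\,\hat d_0}y^{\mathbf c}\prod_aw_a^{L_a\cdot d_0}\Phi\big)$ indexed by $d-d_0$. Both vanish unless $\Delta_i\cdot d\ge j_i$ for all $i$, so the ranges of summation match.
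\end{proof}

\begin{lemma}\label{nondegenerate}
If $\Phi=\sum_{p\in\mathcal P}\lambda_py^p$ is a non-zero polynomial, then $\Pi(\Phi\,y^\bk)\neq0$ for some $\bk\in\N^m$.
\end{lemma}

\begin{proof}
Let $H$ be an ample class on $V$, and let $\ord$ be the valuation on $\Lambda$ given by the $H$-degree. The restriction of $H$ to $\bigcap_aG_a\cong Y$ can be written as $\sum_ih_i\Delta_i$ with $h_i\ge0$. The class \eqref{classes} then has degree
$$\ell(\bk)+\sum_it_i\,(h_i+H\cdot\epsilon_i),$$
where $\ell$ is a linear function and the coefficients of the $t_i$ are positive. A class with all $t_i=0$ exists exactly when $\sum_ik_iv_i=0$, and it has $c_\beta=1$. Hence $\ord\Pi_\bk\ge\ell(\bk)$, with equality if and only if $\sum_ik_iv_i=0$.

Choose $p$ minimizing $\ord\lambda_p+\ell(p)$. Since the fan is complete, there is $\bk\in\N^m$ with $\sum_i(p_i+k_i)v_i=0$. No other $p'\in\mathcal P$ satisfies this equation. So in $\Pi(\Phi\,y^\bk)=\sum_{p'}\lambda_{p'}\Pi_{p'+\bk}$, the term indexed by $p$ has strictly smaller valuation than all the others.
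\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{GSthm} and Lemma \ref{strata}, $\Theta(y^p)\equiv\vartheta_p$ modulo $\fm$ for $p\in\mathcal P$. So the elements $\Theta(y^p)$ with $|p|\le N$ form a basis of $R_{\le N}$. Write $\Theta(Q_{\mathbf j})=\Theta(\Phi)$, where $\Phi$ is a linear combination of the $y^p$ with $p\in\mathcal P$. For every $\bk$, Lemma \ref{radical} gives
$$\Pi(\Phi\,y^\bk)=\Pi(Q_{\mathbf j}\,y^\bk)=0 .$$
By Lemma \ref{nondegenerate}, $\Phi=0$. Thus the relations $Q_{\mathbf j}$ hold in $R$.

The polynomial $Q_{\mathbf j}$ has degree $|\mathbf j|$ in $y$, since $|\mathbf j|=|\mathbf c|+\sum_aL_a\cdot d$, and it is congruent to $y^{\mathbf j}$ modulo $\fm$. Apply Nakayama's lemma to the polynomials of degree at most $N$. It shows that the $y^p$ with $p\in\mathcal P$ span $\Lambda[y]/(Q_{\mathbf j})$. These monomials map to a basis of $R$, so we have the stated presentation.

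Now pass to $R_0\otimes K$. The elements $\cq^{\,\phi_a}$ become zero, while $\cq^{\,\hat d}$ and $\cq^{\,\epsilon_i}$ become invertible. By its weight, $y_i$ becomes a combination of the $\vartheta_l$ with $l$ in the same part $I_a$ as $i$. So the presentation respects the $\N^r$-grading. Put $\bar y_i=\cq^{\,\epsilon_i}y_i$ and regard the $w_a$ as new variables. Since $d=\hat d+\sum_i(\Delta_i\cdot d)\epsilon_i$, we obtain
\begin{gather*}
R_0\otimes K=S\Big/\Big(w_a-\sum_{i\in I_a}\bar y_i\Big)_{1\le a\le r},\\
S=K[\bar y,w]\Big/\Big(\bar y^{\mathbf j}-\cq^{\,d}\,\bar y^{\mathbf c}\prod_aw_a^{L_a\cdot d}\Big)_{\mathbf j}.
\end{gather*}

It remains to identify $S$. Let $\sigma$ be the cone spanned by the vectors $(0,e_a)$ and $(v_i,e_a)$ with $i\in I_a$. Its slice over $(N_1,\dots,N_r)$ is the polytope $\sum_aN_a\nabla_a$. Choose $\kappa_i\in K^\times$ with $\prod_i\kappa_i^{\Delta_i\cdot d}=\cq^{\,d}$ for all $d\in H_2(Y)$. Then
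$$\bar y_i\mapsto\kappa_i\,\chi^{(v_i,e_a)},\qquad w_a\mapsto\chi^{(0,e_a)}$$
defines a homomorphism from $S$ to the semigroup ring of $\sigma$.

The monomials $\bar y^pw^{\mathbf n}$ with $p\in\mathcal P$ and $\mathbf n\in\N^r$ span $S$. Indeed, if $\sum_ih_i\Delta_i$ is ample, each use of a relation to remove a factor $\bar y^{\mathbf j}$ preserves the multidegree and lowers the $h$-weighted degree in $\bar y$. Because $L_a$ is nef, the piecewise linear function sending $\sum_ip_iv_i$ to $\sum_{i\in I_a}p_i$, for $p\in\mathcal P$, is convex. The cone $\sigma$ is therefore the region on or above the graphs of these $r$ functions. So the spanning monomials correspond bijectively to the lattice points of $\sigma$, and $S$ is the semigroup ring of $\sigma$.

In other words, $S$ is the multigraded ring of sections of the line bundles $\sum_aN_a\nabla_a$ on the toric variety of $\sum_a\nabla_a$. The equations $w_a=\sum_{i\in I_a}\bar y_i$ are those of the Batyrev-Borisov mirror, and they become \eqref{BB} on putting $\check x_i=\bar y_i/w_a$. We saw in Section \ref{deg} that $\cq^{\,d}$ is related to $q^d$ by the classical mirror map. This proves \eqref{GS=BB}.
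\end{proof}

\subsection{Examples}

\subsubsection{The quintic threefold}
For $Y=\PP^4$ and $r=1$ there is a single primitive collection, whose class $d$ is that of a line. The mirror algebra of the total space has the single relation
$$y_1y_2y_3y_4y_5=\cq^{\,\hat d}\big(\cq^{\,\phi}+\cq^{\,\epsilon_1}y_1+\dots+\cq^{\,\epsilon_5}y_5\big)^5 .$$
Write $q$ and $\cq$ for $q^d$ and $\cq^{\,d}$. Discarding the horizontal class $\phi$ and rescaling the $y_i$ gives the equation in the introduction, with
$$q=\cq\,\exp\left(\frac{5\sum_{k\ge1}\frac{(5k)!}{(k!)^5}\big(\sum_{j=k+1}^{5k}\frac1j\big)\cq^{\,k}}{\sum_{k\ge0}\frac{(5k)!}{(k!)^5}\cq^{\,k}}\right)=\cq+770\,\cq^{\,2}+1014275\,\cq^{\,3}+\cdots .$$

\subsubsection{The plane cubic}
This case gives an independent check. Here $X$ is a rational elliptic surface with a fiber of type $I_3$. Its intrinsic mirror is the Tate curve with parameter $q^3$, since the fiber class has degree three in $\PP^2$. Theorem \ref{main} gives the curve
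$$\check x_1\check x_2\check x_3=\cq\,(\check x_1+\check x_2+\check x_3)^3,\qquad q=\cq\exp\big(15\cq+\tfrac{333}2\cq^{\,2}+2669\cq^{\,3}+\cdots\big).$$
Its $j$-invariant is
$$\frac{(1-24\cq)^3}{\cq^{\,3}(1-27\cq)}=q^{-3}+744+\cdots,$$
as it should be. The theta functions themselves put the Tate curve in Hesse form, so the linear change in Theorem \ref{main} cannot be omitted.

\subsubsection{Canonical bundles of toric Fano manifolds}
Let $X=\PP(K_S\oplus\mathcal O_S)$ with its toric boundary, where $S$ is a toric Fano manifold. Null curves sweep out only the zero section $D_1$. The only curve of Chern number two through a general point is a fiber, of class $h$. Theorem \ref{period} with $k=2$ then gives
$$1+\delta_1=\sum_\alpha\langle\pt\rangle_{0,1,h+\alpha}\,q^\alpha .$$
By Chan's formula \cite{Chan}, the right hand side is the generating function of the open GW invariants $n_{\beta_1+\alpha}$ of a moment map fiber. So in this case our local factors are the disk counts of \cite{CLLT1}.

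\end{document}
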